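# Stable birational types of almost diagonal cubic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a smooth complex cubic hypersurface of dimension at least 3 is defined by a sum $f+g$ of forms in separate variables, with $f$ ternary. Then its stable birational type is unchanged when the curve $f=0$ is replaced by a 3-isogenous curve. The same method gives new stably rational smooth cubics in every dimension $n\ge3$. For even $n\ge 6$, some of these have no nonzero primitive Hodge class.

## Introduction

Two integral varieties $X$ and $Y$ over a field are *stably birational* if $X\times\mathbf P^r$ and $Y\times\mathbf P^s$ are birational for some $r,s$. A variety stably birational to a point is *stably rational*. A smooth projective stably rational variety is universally $CH_0$-trivial.

Call a cubic form *almost diagonal* if it is a sum of forms in separate variables, none of which involves more than three variables. After work of Voisin [V1], Colliot-Thélène [CT] proved that smooth almost diagonal complex cubics of dimension at least 2 are universally $CH_0$-trivial. Zero-cycles therefore give no information on their stable birational types.

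Much has been learned since. A very general cubic threefold is not stably rational (Engel, de Gaay Fortman and Schreieder [EGS]), and it is stably birational to no other smooth cubic threefold (Voisin [V2]). Tschinkel and Zhang [TZ] found stably rational smooth cubics in every dimension $n\ge3$. Their examples are fibred in stably rational quartic del Pezzo surfaces, in the line of Beauville, Colliot-Thélène, Sansuc and Swinnerton-Dyer [BCSS].

This note proves two results by elementary means.

*Let $f,f'$ be nonsingular ternary cubic forms whose curves are related by an isogeny of degree a power of $3$. Let $g$ be a nonsingular cubic form in at least two other variables. Then the hypersurfaces $f+g=0$ and $f'+g=0$ become birational after multiplication by $\mathbf P^5$* (Theorem 3.2).

Thus every stable birational class meeting the family of almost diagonal cubic threefolds is dense in that family. This applies in particular to the class of the Fermat cubic.

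*For $n\ge3$, every smooth cubic hypersurface in $\mathbf P^{n+1}_{\mathbf C}$ with equation*
$$u^3+v^3+3w(uv+x_1w+x_1^2)+C(x_1,\dots,x_{n-1})=0$$
*is stably rational. If $n\ge6$ is even and the cubic form $C$ is very general, it has no nonzero primitive Hodge class* (Theorems 4.2 and 4.3).

So in even dimension at least 6, stable rationality of a cubic does not force extra algebraic classes. By comparison, the irrationality of the very general cubic fourfold in [KKPY] is derived from the absence of such classes. I have not seen examples of this kind in the literature.

These results fall short of the central questions. I do not decide whether the Fermat cubic threefold is stably rational, nor whether a very general cubic of dimension at least 4 is.

The tools recalled in §1 come from [BCSS] and [CSS], and the idea of applying such surfaces to smooth cubics is from [TZ]. Quotients of cubics by groups of exponent 3 were used by Yang, Yu and Zhu [YYZ] to obtain unirational parametrizations of odd degree. The additional point here is that a certain quotient map of degree 3 preserves the stable birational type.

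## 1. Background

All fields contain $\mathbf C$. We write $(a,b)$ for the Brauer class of the conic $aX^2+bY^2=1$. This symbol is symmetric and bimultiplicative, and $(a,a)=0$. Two conics with the same class are isomorphic. For residues and purity of the Brauer group, see [CS].

Let $K$ be a field, let $L$ be a cubic étale $K$-algebra of discriminant $d$, and let $a\in K^*$. Put $K'=K[t]/(t^2-a)$ and write $\sqrt a$ for the class of $t$. We write $N$ for the norm of $K'/K$ and of its base changes.

**Lemma 1.1.** *If $c\in L^*$ and $N_{L/K}(c)$ is a square, then $(d,c)=0$ in $\operatorname{Br}(L)$.*

*Proof.* Let $L_1$ be a field factor of $L$. Then $L\otimes_KL_1=L_1\times L_2$, where $L_2$ is the quadratic $L_1$-algebra of discriminant $d$. If $(c_1,c_2)$ is the image of $c$, then $c_1N_{L_2/L_1}(c_2)$ is a square. Hence $c_1$ is a norm from $L_2$. ∎

The next statement is a form of the rationality of universal torsors over Châtelet surfaces ([BCSS], [CSS]). We include a short proof.

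**Proposition 1.2.** *Let $\theta$ generate $L$ and let $c\in L^*$. Let $V$ be the $K$-variety*
$$x-\theta=c\,N(\eta),\qquad x\in\mathbf A^1,\quad \eta\in L\otimes_KK'.$$
*If $V$ has a $K$-point with $\eta$ invertible, then $V$ is $K$-rational of dimension $4$.*

*Proof.* Over an algebraic closure the equations read $x-\theta_i=c_i\eta_i\eta_i'$ for $i=1,2,3$. So $V$ is geometrically integral of dimension 4.

Write $cN(\eta)=h_0(\eta)+h_1(\eta)\theta+h_2(\eta)\theta^2$. The $h_i$ are hermitian forms of rank at most 3 over $K'$, and $V$ is given by $h_2=0$, $h_1=-1$. The form $h_2$ is nondegenerate: geometrically it is diagonal, with coefficients $c_i/\prod_{j\ne i}(\theta_i-\theta_j)$.

The given point $\eta_0$ is isotropic for $h_2$. Complete it to a basis $\eta_0,e,e'$ in which
$$h_2(\lambda\eta_0+\beta e+\gamma e')=\lambda\bar\beta+\bar\lambda\beta+\delta N(\gamma).$$
For $\tau\in K'$ put $e_\tau=e+\tau e'-\frac12\delta N(\tau)\eta_0$. A general vector is uniquely of the form $\lambda\eta_0+\beta e_\tau$, and $h_2$ takes the value $\lambda\bar\beta+\bar\lambda\beta$ on it. The equation $h_2=0$ therefore means $\beta=s\sqrt a\,\lambda$ with $s\in\mathbf A^1$. The remaining equation is
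$$N(\lambda^{-1})=-h_1(\eta_0+s\sqrt a\,e_\tau)=1+c_1(\tau)s+c_2(\tau)s^2 .$$
Over the field generated by the two coordinates of $\tau$, this is a geometrically integral quadric surface. It has the smooth rational point $\lambda=1$, $s=0$, so it is rational. ∎

**Proposition 1.3.** (i) *If $f,f',g$ are nonsingular complex cubic forms and the direct sums $f+g$ and $f'+g$ are equivalent, then $f$ and $f'$ are equivalent.*

(ii) *Birational smooth complex cubic threefolds are isomorphic.*

Part (i) follows from the uniqueness of the decomposition into indecomposable forms [H]. Part (ii) follows from the birational invariance of the Griffiths component and the Torelli theorem [CG].

## 2. Stably birational Châtelet surfaces

Let $P\in K[m]$ be monic and separable of degree 3, with $P(0)\neq0$. Put $L=K[\mu]/P(\mu)$. Let $\Sigma(a,P)$ be the surface
$$y^2-az^2=mP(m).$$
On $\Sigma=\Sigma(a,P)$ consider the class
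$$A=(a,\,1-\mu/m)\in\operatorname{Br}(L\otimes_KK(\Sigma)).$$
Since $(a,mP(m))=0$ on $\Sigma$, we have $A=(a,c)$ with $c=(m-\mu)P(m)$. The norm of $c$ to $K(\Sigma)$ is $P(m)^4$. Lemma 1.1 therefore gives
$$A=(a,c)=(ad,c).\tag{2.1}$$

**Proposition 2.1.** (i) ([BCSS]) *If $a/d$ is a square, then $\Sigma\times\mathbf P^3$ is $K$-rational.*

(ii) *Let $\Sigma'=\Sigma(a',P')$ be a second such surface, with class $A'$. Suppose its cubic algebra is identified with $L$, and that $a'$ equals $a$ or $ad$ modulo squares. Suppose there are dominant rational maps $\varphi:\Sigma'\dashrightarrow\Sigma$ and $\varphi':\Sigma\dashrightarrow\Sigma'$ with $\varphi^*A=A'$ and $\varphi'^*A'=A$. Then $\Sigma\times\mathbf P^5$ and $\Sigma'\times\mathbf P^5$ are $K$-birational.*

*Proof.* Let $M/K$ be a field extension, and let $b\in(L\otimes M)^*$ have square norm. Take the conic of class $A+(a,b)$ over $L\otimes M(\Sigma)$. Let $Z_b$ be an $M$-variety fibred over $\Sigma_M$ whose generic fibre is the Weil restriction of this conic to $M(\Sigma)$. Then $Z_b$ is birational to the variety
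$$1-\mu/m=bN(\eta),\qquad y^2-az^2=mP(m).$$
With $x=1/m$ and $\theta=1/\mu$, the first equation becomes $x-\theta=-(b/\mu)N(\eta)$. It defines a variety $V_b$ as in Proposition 1.2. Taking norms from $L$ in that equation shows that $(a,mP(m))=0$ on $V_b$. Hence
$$Z_b\ \text{ is $M$-birational to }\ V_b\times\mathbf P^1 .\tag{2.2}$$

(i) Take $M=K$ and $b=1$. By (2.1) we have $A=0$, so $Z_1$ is birational to $\Sigma\times\mathbf P^3$. The variety $V_1$ has the point $x=0$, $\eta=1$. We conclude by (2.2) and Proposition 1.2.

(ii) Let $Z$ be fibred over $\Sigma\times\Sigma'$, with generic fibre the Weil restriction of the conic of class $A+A'$. Put $M=K(\Sigma')$. By (2.1) for $\Sigma'$ we have $A'=(a,c')$, where $c'\in(L\otimes M)^*$ has square norm. So the generic fibre of $Z\to\Sigma'$ is birational to $Z_{c'}$.

Put $m_0=\varphi^*m\in M$. Then
$$(a,(1-\mu/m_0)/c')=\varphi^*A+A'=0.$$
Thus $V_{c'}$ has an $M$-point with $m=m_0$ and $\eta$ invertible. By (2.2) and Proposition 1.2, $Z$ is birational to $\Sigma'\times\mathbf P^5$. The hypotheses are symmetric, so $Z$ is also birational to $\Sigma\times\mathbf P^5$. ∎

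For $\alpha\in K^*$ and $\rho\in K\setminus\{0,1\}$, let $S(\alpha,\rho)\subset\mathbf A^4_K$ be the surface
$$m_1+m_2+m_3=3,\qquad m_1m_2m_3=\rho+\alpha y^2 .$$

**Proposition 2.2.** *The varieties $S(\alpha,\rho)\times\mathbf P^5$ and $S(-\alpha,1-\rho)\times\mathbf P^5$ are $K$-birational.*

*Proof.* Call the two surfaces $S$ and $S'$, and write $n_1,n_2,n_3,y$ for the coordinates on $S'$. We check the hypotheses of Proposition 2.1(ii).

*The Châtelet models.* Put $m=m_1$ and $P(m)=m(3-m)^2-4\rho$. The equation of $S$ is
$$m(m_2-m_3)^2+4\alpha y^2=P(m).$$
This is a conic over $K(m)$ of class $(mP,\alpha P)$. The definition of $P$ shows that $(mP,\rho P)=0$, so the class equals $(\alpha\rho,mP)$. Hence $S$ is birational, over the $m$-line, to $\Sigma(\alpha\rho,P)$.

Likewise, with $n=n_1$ and $P'(n)=n(3-n)^2-4(1-\rho)$, the surface $S'$ is birational to $\Sigma(\alpha(1-\rho),P')$.

We have $P'(n)=-P(4-n)$. We identify the two cubic algebras by taking $\nu=4-\mu$ as the root of $P'$. The discriminant of $P$ is $432\rho(1-\rho)$, so $a'=ad$ modulo squares. Since
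$$4\rho=\mu(3-\mu)^2,\qquad 4(1-\rho)=\nu(3-\nu)^2,\tag{2.3}$$
the two Brauer classes are
$$A=(\alpha\mu,\,1-\mu/m),\qquad A'=(\alpha\nu,\,1-\nu/n).$$

*The map.* Let $\omega$ be a primitive cube root of unity and write $m_{j+1}=1+\omega^ju+\omega^{-j}v$ for $j=0,1,2$. Put
$$r=m_1m_2m_3=1+u^3+v^3-3uv,\qquad (n_1,n_2,n_3)=\Big(\frac{1-r}{uv},\ \frac{u^2}{v},\ \frac{v^2}{u}\Big).$$
Then $n_1+n_2+n_3=3$ and $n_1n_2n_3=1-r$. Keeping $y$, we get a rational map $\varphi':S\dashrightarrow S'$. It is dominant, since $uv=n_2n_3$ and $u^3=n_2^2n_3$.

It suffices to prove $\varphi'^*A'=A$, because the same construction applied to $S'$ then provides $\varphi$. As $r-\rho=\alpha y^2$ on $S$, we must show
$$\big((r-\rho)\mu,\ 1-\mu/m\big)=\big((r-\rho)\nu,\ 1-\nu/n\big).\tag{2.4}$$

*The generic case of (2.4).* Let $\mu$ be an indeterminate and put $k=\mathbf C(\mu)$. Put $\nu=4-\mu$ and define $\rho$ by (2.3). We compare residues on $\mathbf A^2_k=\operatorname{Spec}k[u,v]$, using
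$$4(r-\rho)=P(m)-m(m_2-m_3)^2=n(n_2-n_3)^2-P'(n).\tag{2.5}$$

Let $D$ be a prime divisor other than the smooth cubic curve $r=\rho$. Then $r-\rho$ is a unit at $D$.

The left side of (2.4) can ramify at $D$ only if $m=\mu$ or $m=0$ on $D$. In the first case $(r-\rho)\mu$ is a square on $D$ by (2.5). In the second case $r=0$, and it is a square by (2.3). So the residue is trivial.

The right side can ramify only if $n=\nu$ or $n=0$ on $D$. In the first case $(r-\rho)\nu$ is a square on $D$ by (2.5). In the second case $r=1$, and it is a square by (2.3). Again the residue is trivial.

On the curve $r=\rho$ the two residues are the classes of $1-\mu/m$ and $1-\nu/n$. The identity $3m\,uv=(m-1)^3+1-r$ and (2.3) give, on this curve,
$$1-\frac\nu n=-\frac13\Big(1-\frac\mu m\Big)\Big(\frac{2m+\mu-3}{\mu-1}\Big)^2 .$$
So the residues agree. The difference of the two sides of (2.4) thus lies in $\operatorname{Br}(\mathbf A^2_k)=\operatorname{Br}(k)$, which vanishes by Tsen's theorem.

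*The general case.* Let $U\subset\operatorname{Spec}\mathbf C[\mu,u,v]$ be the open set where the four entries in (2.4) are units. Since $U$ is smooth, its Brauer group injects into that of its function field. So (2.4) holds in $\operatorname{Br}(U)$. In each field factor of $L\otimes K(S)$ we have $\mu\nu\ne0$, and $u,v$ are algebraically independent over $K(\mu)$. Hence $(\mu,u,v)$ is a point of $U$ with values in that factor, and (2.4) holds there. ∎

## 3. Almost diagonal cubic hypersurfaces

Let $F$ be a cubic form and $l$ a linear form in $n\ge3$ variables over $\mathbf C$. Define a cubic hypersurface $X(F,l)$ of dimension $n$ by
$$m_1+m_2+m_3=3l,\qquad m_1m_2m_3=F .$$
In the coordinates $m_{j+1}=l+\omega^ju+\omega^{-j}v$, its equation in $\mathbf P^{n+1}$ is
$$u^3+v^3-3luv+l^3-F=0.\tag{3.1}$$
The partial derivatives in $u$ and $v$ vanish exactly when $u=v=0$ or $(u,v)=(\omega^jl,\omega^{-j}l)$. The other partial derivatives are then those of $l^3-F$, respectively of $-F$. Hence $X(F,l)$ is smooth if and only if both $F$ and $l^3-F$ are nonsingular.

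**Proposition 3.1.** *If $X(F,l)$ is smooth, so is $X(l^3-F,l)$, and their products with $\mathbf P^5$ are birational.*

*Proof.* Smoothness follows from the criterion above. If $l=0$, the two cubics are isomorphic, so assume $l\neq 0$.

Since $n\ge3$, the forms $F$ and $l$ have a common zero. Choose coordinates $l,x_1,\dots,x_{n-2},y$ in which this zero is $(0:\dots:0:1)$. Then $F=\alpha y^2+\beta y+\gamma$, where $\alpha,\beta,\gamma$ are forms in the other variables. We have $\alpha\ne0$ because $F$ is nonsingular.

Set $l=1$ and $K=\mathbf C(x_1,\dots,x_{n-2})$. After translating $y$ we have $F=\rho+\alpha y^2$ with $\rho\in K$. The forms $F$ and $l^3-F$ are irreducible, so $\rho\ne0,1$.

The function fields of the two cubics are therefore those of the $K$-surfaces $S(\alpha,\rho)$ and $S(-\alpha,1-\rho)$. Apply Proposition 2.2. ∎

**Theorem 3.2.** *Let $f,f'$ be nonsingular ternary cubic forms whose curves $E,E'$ are related by an isogeny of degree a power of $3$. Let $g$ be a nonsingular cubic form in at least two other variables. Let $X$ and $X'$ be the hypersurfaces $f+g=0$ and $f'+g=0$. Then $X\times\mathbf P^5$ and $X'\times\mathbf P^5$ are birational.*

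*Proof.* Up to linear equivalence, $f$ is determined by the isomorphism class of $E$. We may therefore assume $E'=E/H$ with $H$ of order 3. Choose Hesse coordinates
$$f=u^3+v^3+z^3-3t\,uvz$$
in which $H$ acts through $\operatorname{diag}(\omega,\omega^2,1)$.

If $t=0$, the automorphism $z\mapsto\omega z$ descends to an automorphism of $E/H$ of order 3 with a fixed point. Then $j(E')=0=j(E)$, and there is nothing to prove.

If $t\ne0$, put $l=tz$ and $\lambda=1-t^{-3}$. Then $E$ is the curve
$$E_\lambda:\quad m_1+m_2+m_3=3l,\qquad m_1m_2m_3=\lambda l^3,$$
and $X=X(\lambda l^3-g,\,l)$. The formulas for $n_1,n_2,n_3$ in §2 identify $E_\lambda/H$ with $E_{1-\lambda}$. Hence $X'\simeq X((1-\lambda)l^3+g,\,l)$, and Proposition 3.1 applies. ∎

**Corollary 3.3.** *Every smooth almost diagonal cubic of dimension $n\ge3$ is stably birational to infinitely many pairwise non-isomorphic smooth almost diagonal cubics of dimension $n$. For $n=3$ these are pairwise non-birational, and they are dense, for the Euclidean topology, among almost diagonal cubic threefolds.*

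*Proof.* Nonsingular binary cubic forms are diagonalizable. So the equation can be written $f+g=0$ with $f$ ternary and $g$ almost diagonal. For $n=3$ we may take $g=x^3+y^3$.

If $E=\mathbf C/(\mathbf Z+\mathbf Z\tau)$, every point of the orbit $SL_2(\mathbf Z[1/3])\cdot\tau$ defines a curve related to $E$ by an isogeny of 3-power degree. This orbit is dense in the upper half-plane. We conclude by Theorem 3.2 and Proposition 1.3. ∎

## 4. Stably rational cubic hypersurfaces

**Proposition 4.1.** *Let $n\ge3$ and let $D$ be a cubic form in $x_1,\dots,x_{n-1}$. If the hypersurface*
$$Y:\quad u^3+v^3+z^3-3uv(z+x_1)+D=0$$
*is smooth, then $Y\times\mathbf P^3$ is rational.*

*Proof.* By (3.1), $Y=X(l^3-z^3-D,\,l)$ with $l=z+x_1$. In particular $D$ is nonsingular. Set $x_1=1$ and $K=\mathbf C(x_2,\dots,x_{n-1})$. The element $\kappa=4D-1$ of $K$ is then nonconstant. The function field of $Y$ is that of the $K$-surface
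$$m_1+m_2+m_3=3z+3,\qquad 4m_1m_2m_3=3(2z+1)^2-\kappa .$$

Put $m=m_1$, $b=3m-4$ and $e=3-2m$. Define a monic cubic polynomial $P(m)$ by
$$4P=me^2-\kappa b .$$
Completing the square in $z$ turns the equation into
$$3b\,(2z+1+me/b)^2-4m\,(m_2-m_3)^2=16P/b .$$
This is a conic over $K(m)$ of class $(P,mb)$.

The definition of $P$ gives $(mP,\kappa bP)=0$, and $3m-b=4$ gives $(m,b)=0$. Expanding the first symbol, we find $(P,mb)=(\kappa,mP)$. So the surface is birational to $\Sigma(\kappa,P)$.

Finally $P(0)=\kappa$ and
$$4P(1+s)=4s^3-3(1+\kappa)s+(1+\kappa),$$
so $P$ has discriminant $\frac{27}{16}\kappa(1+\kappa)^2$. Proposition 2.1(i) applies, and $K$ is purely transcendental over $\mathbf C$. ∎

For a cubic form $C$ in $x_1,\dots,x_{n-1}$, let $X_C\subset\mathbf P^{n+1}$ be the hypersurface
$$u^3+v^3+3w(uv+x_1w+x_1^2)+C=0 .$$

**Theorem 4.2.** *Let $n\geq 3$. For general $C$ the cubic $X_C$ is smooth. Whenever it is smooth, $X_C\times\mathbf P^5$ is rational.*

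*Proof.* Put $l=-w$, $z=l-x_1$, $D=x_1^3-C$ and $F=z^3+D$. By (3.1), $X_C=X(F,l)$. We have
$$l^3-F=3x_1(w+x_1/2)^2+C-\tfrac34x_1^3 .$$
So $X_C$ is smooth as soon as the forms $C-x_1^3$, $C-\frac34x_1^3$ and $C|_{x_1=0}$ are nonsingular. This holds for general $C$.

The cubic $X(l^3-F,l)$ is the hypersurface $Y$ of Proposition 4.1. We conclude by Proposition 3.1. ∎

**Theorem 4.3.** *Let $n\ge6$ be even. For very general $C$, the stably rational cubic $X_C$ has no nonzero Hodge class in $H^n_{\rm prim}(X_C,\mathbf Q)$.*

*Proof.* We use Griffiths' description of the cohomology of a hypersurface [V3, Chapter 6]. Let $R$ be the Jacobian ring of $X_C$ and put $k=n/2+1$. The primitive cohomology of type $(n/2,n/2)$ is identified with $R_k$. The derivative of the period map is given by multiplication, and the pairing $R_k\times R_k\to R_{2k}$ is perfect.

Let $I=(x_1,\dots,x_{n-1})\subset R$. For very general $C$, a Hodge class $\sigma\in R_k$ stays Hodge under all small deformations of $C$. It is therefore killed by every cubic form in the $x_i$, and so it is orthogonal to $(I^3)_k$. Now
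$$R/I=\mathbf C[u,v,w]/(u^2+vw,\ v^2+uw,\ uv,\ w^2)$$
has basis $1,u,v,w,uw,vw$. These elements generate $R$ over $\mathbf C[x_1,\dots,x_{n-1}]$. If $n\ge8$, then $k\ge5$, so $(I^3)_k=R_k$ and $\sigma=0$.

Let $n=6$. The group $\mathfrak S_3$ acts on $X_C$, generated by $\tau:(u,v)\mapsto(\omega u,\omega^2v)$ and $\iota:(u,v)\mapsto(v,u)$. The identification with $R_4$ is $\tau$-equivariant, since $\tau$ has determinant 1. The space $R_4/(I^3)_4$ is spanned by the classes of $x_ix_juw$ and $x_ix_jvw$, so it has no nonzero $\tau$-invariant vector. Hence there is no nonzero $\tau$-invariant primitive Hodge class.

The space of primitive Hodge classes is therefore a sum of copies of the two-dimensional irreducible representation of $\mathfrak S_3$. If it is nonzero, it contains a nonzero $\iota$-invariant class. We exclude this.

The involution $\iota$ is attached to an Eckardt point $p$, and we argue as in [LPZ]. With $F$ as in the previous proof and $y=m_2-m_3$, the equation of $X_C$ is
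$$m_1y^2=m_1(3l-m_1)^2-4F.$$
Projection from $p$ identifies $(\mathrm{Bl}_pX_C)/\iota$ with the blow-up of $\mathbf P^6$ along the cubic fourfold $W=\{m_1=F=0\}$. Thus
$$H^6_{\rm prim}(X_C,\mathbf Q)^\iota\simeq H^4_{\rm prim}(W,\mathbf Q)(-1).$$

The equation of $W$ is $z^3+D=0$ with $D$ very general. Let $R'$ be the Jacobian ring of $D$. The primitive $(2,2)$-part of $W$ is $R'_3\oplus zR'_2$. A Hodge class is killed by $R_3'$, as above. Since $R'_2\times R'_3\to R'_5$ is perfect, the class lies in the first summand. On that summand the automorphism $z\mapsto\omega z$ of $W$ acts by a non-real scalar. A rational class in it is therefore zero. ∎

**Remark 4.4.** For $n\ge8$ the argument on Hodge classes uses very little about the equation. It should also apply to variants of the examples in [TZ].

**Remark 4.5.** I do not know any smooth almost diagonal cubic of odd dimension that is stably rational. By Corollary 3.3, a single such threefold would give a dense set of them in the almost diagonal family. It is natural to ask whether Theorem 3.2 holds for isogenies of arbitrary degree.
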